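\documentclass{llncs}
\usepackage{amsmath,amssymb}

\newcommand{\Order}{\mathcal{O}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\eps}{\epsilon}

\title{HIMA: History-Independent Memory Allocation
for Objects of Arbitrary Sizes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}

\begin{document}

\maketitle

\begin{abstract}
We give a strongly \emph{history-independent memory allocator} (HIMA) for
objects of arbitrary sizes. Each object is stored contiguously, all addresses
are determined by the current set of objects and a random tape, and the memory
in use is at most $1+\eps$ times the total size of the objects. Inserting or
deleting an object moves, in expectation, only $\mathrm{polylog}(1/\eps)$
times its size. Earlier bounds of this kind either restricted the object sizes
or let the layout depend on past operations. Kuszmaul conjectured that large
objects force an overhead of $\Omega(1/\eps)$. Our result disproves this for
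history-independent allocators, for which it had remained open. Together with
a known lower bound, it shows that their optimal overhead is
$(\log(1/\eps))^{\Theta(1)}$. The proof parallels the principle behind the
Compressed Random Access Memory of Jansson, Sadakane, and Sung: when entropy is
insensitive to small changes, one table can serve many similar inputs.
\end{abstract}


\section{Introduction}

File systems, databases, and compressed memories all keep a changing
collection of variable-length objects in one array. The positions of the
objects can reveal more than their contents do. For example, someone who
inspects a disk may learn in which order its records were written, or that a
record of a certain length has been erased. For medical files or ballots, this
information may be the very thing that has to be protected.

A simple remedy is to store the objects side by side, sorted by name. This
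wastes no space and keeps no trace of the past. However, a single update may
then shift almost all of the data.

We would like to have the same privacy with little movement, and so we study
the following task. An \emph{object} $x$ has a name and a positive integer size
$\mu(x)$. For a finite set $S$ of objects, let $\mu(S)$ be its total size and
$|S|$ its cardinality. A \emph{layout} of $S$ assigns to each $x\in S$ an
interval of $\mu(x)$ consecutive nonnegative addresses, with no two intervals
overlapping. An \emph{allocator} maintains a layout under two operations:
\begin{itemize}
\item[$\bullet$] \texttt{insert}$(S,x)$: Replace $S$ by $S+x=S\cup\{x\}$.
\item[$\bullet$] \texttt{delete}$(S,x)$: Replace $S$ by $S-x=S\setminus\{x\}$.
\end{itemize}
The \emph{cost} of an operation is the total size of $x$ and of all objects
whose addresses change. Its \emph{overhead} is the cost divided by $\mu(x)$.
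An allocator has \emph{load factor} $1-\eps$ if, in a memory of size $M$, it
handles all sets with $\mu(S)\le(1-\eps)M$. It is \emph{strongly history
independent}~\cite{HHMPR05,NT01} if the layout is a function of $S$ and of a
random tape that is fixed in advance. We omit the word ``strongly'' from now on.

\medskip
\noindent
\textbf{History-independent allocation in special cases:}
Naor and Teague~\cite{NT01} asked in 2001 whether variable-size objects admit
history-independent allocation with low overhead. Kuszmaul~\cite{Kus23}
achieved constant expected overhead at a constant load factor. At load factor
$1-\eps$, he achieved $\Order(\log\eps^{-1})$ for objects of size
$\Order(\eps^4M)$. For larger objects, he conjectured that the folklore bound of
$\Order(\eps^{-1})$ cannot be improved, and he suggested sizes between
$\eps M$ and $2\eps M$ as a hard case.

\medskip
\noindent
\textbf{History-dependent allocation:}
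Farach-Colton, Kuszmaul, Sheffield, and Westover~\cite{FKSW24} refuted the
conjecture for unrestricted allocators, with expected overhead
$\eps^{-1/2}\,\mathrm{polylog}\,\eps^{-1}$. Jin~\cite{Jin26} reduced this to
$\Order(\log^4\eps^{-1}(\log\log\eps^{-1})^2)$, and also proved a lower bound
of $\Omega(\log\eps^{-1})$ for every allocator. Both upper bounds use the
history: new objects are appended at the end, and parts of the memory are
rebuilt after enough operations have taken place.

\medskip
\noindent
\textbf{History-independent allocation of arbitrary objects:}
These results leave Kuszmaul's conjecture open for history-independent
allocators, which were the subject of his paper. We know of no such allocator
with overhead $o(\eps^{-1})$ for arbitrary sizes, or even for sizes between
$\eps M$ and $2\eps M$.

\subsection{Our contributions}

We show that polylogarithmic overhead is possible for all sizes. As is usual
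for this problem, only the movement of data is charged. We make no claim about
the time needed to compute a layout. The random tape is unbounded, so it
provides fully random hash functions. Expectations are taken over the tape, and
the bounds hold for each single operation of any sequence that is chosen
independently of the tape.

Our first allocator, the \emph{gap-free HIMA}, wastes no space at all.

\begin{theorem}\label{th:main1}
For every $N\ge4$, there is a history-independent allocator that stores every
set $S$ with $\mu(S)\le N$ in the addresses $[0,\mu(S))$, and supports
\textnormal{\texttt{insert}} and \textnormal{\texttt{delete}} with expected
overhead $\Order(\log^{10}N\,(\log\log N)^2)$.
\end{theorem}

The proof is in Section~\ref{sec:hima}. Suppose now that all sizes are at least
$\eps M$, and round them up to multiples of $\max\{1,\lfloor\eps^2M\rfloor\}$.
This at most doubles each size, and adds at most $\eps M$ to the total.
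Theorem~\ref{th:main1} with $N=\Order(\eps^{-2})$ then covers the case that was
conjectured to be hard:

\begin{corollary}
For $0<\eps\le1/4$ and objects of size at least $\eps M$, there is a
history-independent allocator with load factor $1-\eps$ and expected overhead
$\Order(\log^{10}\eps^{-1}(\log\log\eps^{-1})^2)$.
\end{corollary}

Our second allocator, the \emph{extended HIMA}, needs no assumption on the
sizes or on their total.

\begin{theorem}\label{th:main2}
For every $0<\eps\le1/4$, there is a history-independent allocator that stores
every finite set $S$ within $[0,(1+\eps)\mu(S))$, and supports
\textnormal{\texttt{insert}} and \textnormal{\texttt{delete}} with expected
overhead $\Order(\log^{10}\eps^{-1}(\log\log\eps^{-1})^2)$. In particular, it
has load factor $1-\eps$ in a memory of any size.
\end{theorem}

Appendix~\ref{app:extended} contains the proof.

Table~\ref{tbl:comparison} places these bounds next to the earlier ones. By
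Jin's lower bound, the optimal overhead of history-independent allocation is
$(\log\eps^{-1})^{\Theta(1)}$. We do not determine the exponent. Randomness is
necessary, because Jin also showed that every allocator has an operation with
expected squared overhead $\Omega(\eps^{-1/7})$.

\begin{table}[tb]
\centering
\caption{Expected overhead at load factor $1-\eps$ in a memory of size $M$.
The upper part lists history-dependent allocators, and the lower part lists
history-independent ones.}
\label{tbl:comparison}
\begin{tabular}{l@{\qquad}l@{\qquad}l}
Object sizes & Overhead & Ref.\\ \hline
arbitrary & $\Order(\eps^{-1})$ & folklore\\
arbitrary & $\eps^{-1/2}\,\mathrm{polylog}\,\eps^{-1}$ & \cite{FKSW24}\\
arbitrary & $\Order(\log^4\eps^{-1}(\log\log\eps^{-1})^2)$ & \cite{Jin26}\\
\hline
$\Order(\eps^4M)$ & $\Order(\log\eps^{-1})$ & \cite{Kus23}\\
arbitrary & $\Order(\log^{10}\eps^{-1}(\log\log\eps^{-1})^2)$ & New\\ \hline
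\end{tabular}
\end{table}

Like Jin, we combine the objects into \emph{blocks} that have few distinct
sizes. He finds the blocks by repeatedly applying a theorem of Erd\H{o}s and
S\'ark\"ozy~\cite{ES92} to the objects that are still left. For history
independence, the partitions of $S$ and $S+x$ must also be nearly the same,
although they are computed separately. A greedy procedure does not guarantee
this. One new object may change several of the leftovers of a round, and the
effect may multiply from round to round.

Our solution has a parallel in the Compressed Random Access Memory
(CRAM) of Jansson, Sadakane, and Sung~\cite{JSS12}. They proved that one edit
has little effect on the empirical entropy of a string, so that a code table
remains useful long after it was built. We study the entropy
of a random subset sum. This entropy can be sensitive to some objects, but it
becomes insensitive to all remaining ones once a limited number are set aside
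(Theorem~\ref{th:entropy}). From this we obtain a short \emph{table} that fixes
the block sizes and works for all sets similar to~$S$. The CRAM keeps an old
table for a whole phase. We cannot remember an old table, so we choose one by a
randomized rule that rarely distinguishes $S$ from $S+x$. Whether an object is
left for the next round depends only on its size and on the table. Hence, as
long as the tables agree, a difference of one object remains a difference of at
most one object.

\subsection{Organization of the paper}

Section~\ref{sec:prelim} fixes the notation and states the known results that
we use. Section~\ref{sec:entropy} studies the entropies of similar sets.
Section~\ref{sec:memory} and Appendix~\ref{app:memory} treat objects with few
distinct sizes. The gap-free HIMA is built in Section~\ref{sec:hima}, and the
extended HIMA in Appendix~\ref{app:extended}. Section~\ref{sec:conclusion}
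lists the questions that remain.


\section{Preliminaries}\label{sec:prelim}

Logarithms are to base~2, and $[n]=\{1,\dots,n\}$. The \emph{distance} between
two layouts is the total size of the objects that occur in only one of them or
have different addresses in them. It is symmetric and satisfies the triangle
inequality. For a history-independent allocator, the cost of inserting $x$ into
$S$ and the cost of deleting it from $S+x$ both equal the distance between the
layouts of $S$ and $S+x$. We therefore analyze only insertions.

By increasing $N$, we may assume that $N=2^L-1$, where the integer $L$ exceeds
a sufficiently large constant. Except in Appendix~\ref{app:extended}, all sets
have total size at most $N$, and hence at most $N$ elements.

\subsection{Subset-sum entropy}

For a set $U$ of objects, let $\Sigma(U)=\{\mu(R):R\subseteq U\}$. Let $H(U)$ be
the Shannon entropy of $\mu(R)$ for a uniformly random subset $R\subseteq U$.

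A \emph{cell} is a pair $(U,R)$ with $R\subseteq U$. For a positive integer
$e$, the cell is \emph{$e$-flexible} if both $\mu(R)+e$ and $\mu(R)-e$ belong to
$\Sigma(U)$. In other words, by exchanging objects between $R$ and
$U\setminus R$, we can make $R$ larger or smaller by exactly~$e$. Flexibility is
\emph{monotone}: it is preserved when a new object is added to $U$, whether or
not the object is also added to $R$.

A \emph{$\lambda$-cell of $A$} is a random cell in which each object of $A$
joins $U$ independently with probability $\lambda$, and $R$ is a uniformly
random subset of $U$. The \emph{subset-sum entropy} of $A$ is
$H_\lambda(A)=\Ex[H(U)]$. Since $\Sigma(U)\subseteq\{0,\dots,N\}$, we have
$0\le H_\lambda(A)\le L$.

We shall need two tail bounds. The second is the Chernoff bound for negatively
associated variables.

\begin{lemma}[Bernstein's inequality]\label{lem:bernstein}
Let $Y$ be a sum of independent random variables, each of which differs from
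its mean by at most $1$. If $Y$ has variance at most $v$, then
$\Pr[\,|Y-\Ex Y|\ge z\,]\le2\exp(-z^2/(2v+2z/3))$ for all $z>0$.
\end{lemma}

\begin{lemma}[\cite{DR98}]\label{lem:na}
Throw distinguishable balls independently into bins. Consider $h$ events that
depend on the contents of pairwise disjoint sets of bins, and that are
preserved when balls are added. If each event has probability at least $1/4$,
then fewer than $h/8$ of them occur with probability at most $\exp(-h/32)$.
\end{lemma}

\subsection{Review of Kuszmaul's allocator}

The following result handles very small objects. We use it as a black box, and
only in Appendix~\ref{app:extended}.

\begin{lemma}[\cite{Kus23}]\label{lem:kuszmaul}
There is a constant $c>0$ with the following property. For every
$0<\eps<1/2$ and every memory size $P$, there is a history-independent
allocator for objects of size at most $c\eps^4P$ that has load factor $1-\eps$
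and expected overhead $\Order(\log\eps^{-1})$.
\end{lemma}


\section{Entropies of similar sets}\label{sec:entropy}

This section proves our counterpart of the entropy stability theorem
of~\cite{JSS12}. It will supply the flexible cells with which
Section~\ref{sec:hima} adjusts the sizes of blocks.

\begin{theorem}\label{th:entropy}
For every set $S$ and every $0<\lambda\le1$, there is a subset $S^*\subseteq S$
with $|S\setminus S^*|\le4L/\lambda$ such that every $x\in S^*$ has the
following two properties:
\begin{itemize}
\item[$\bullet$] $H_\lambda(S^*)-H_\lambda(S^*-x)\le\lambda/4$.
\item[$\bullet$] A $\lambda$-cell of $S^*$ is $\mu(x)$-flexible with probability
at least $1/2$.
\end{itemize}
\end{theorem}

The link between the two properties is the next lemma.

\begin{lemma}\label{lem:increment}
For every set $A$ and every object $x\notin A$,
\[
H_\lambda(A+x)-H_\lambda(A)\ \ge\ \frac{\lambda}{2}\,
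\Pr[\mbox{a $\lambda$-cell of $A$ is not $\mu(x)$-flexible}].
\]
\end{lemma}

\begin{proof}
Fix $U\subseteq A$. Let $R$ be a uniformly random subset of $U$, let $\beta$ be
an independent fair bit, and put $Y=\mu(R)+\beta\mu(x)$. The entropy of $Y$ is
$H(U+x)$, and its entropy given $\beta$ is $H(U)$. Hence $H(U+x)-H(U)$ is the
mutual information of $Y$ and $\beta$. This equals $1$ minus the entropy of
$\beta$ given $Y$, so it is at least the probability that the value of $Y$
determines~$\beta$.

The value of $Y$ determines $\beta$ if $\beta=1$ and
$\mu(R)+\mu(x)\notin\Sigma(U)$. It also does so if $\beta=0$ and
$\mu(R)-\mu(x)\notin\Sigma(U)$. Therefore
\[
H(U+x)-H(U)\ \ge\ \tfrac12\Pr_R[(U,R)\mbox{ is not $\mu(x)$-flexible}].
\]
Now let $U$ be the first component of a $\lambda$-cell of $A$. Then
$H_\lambda(A+x)-H_\lambda(A)=\lambda\,\Ex[H(U+x)-H(U)]$, and the lemma follows.
\qed
\end{proof}

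\begin{proof}(of Theorem~\ref{th:entropy})
Start with $S$, and repeatedly remove any object whose removal lowers
$H_\lambda$ by more than $\lambda/4$. Since $0\le H_\lambda\le L$, this stops
after at most $4L/\lambda$ removals. The remaining set $S^*$ has the first
property. For $x\in S^*$, Lemma~\ref{lem:increment} shows that a $\lambda$-cell
of $S^*-x$ is $\mu(x)$-flexible with probability at least $1/2$. By
monotonicity, the same holds for a $\lambda$-cell of $S^*$.
\qed
\end{proof}


\section{Memory management}\label{sec:memory}

Objects of equal size are interchangeable: the hole left by one can be filled
exactly by another. The memory manager of the CRAM~\cite{JSS12} is based on this
fact, although it may cut a block into two pieces. For contiguous objects with
$t$ distinct sizes, all within a factor of two, Jin~\cite{Jin26} derived an
overhead of $\Order(t\log N)$ from the method of~\cite{FKSW24}. We need a
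history-independent version, in which the sizes are unrestricted and are not
known in advance.

\begin{theorem}\label{th:few}
There is a history-independent allocator that stores every set $B$ with
$\mu(B)\le N$ in $[0,\mu(B))$ and has the following property for every $t$. If
the objects of $B+x$ have at most $t$ distinct sizes, then the expected distance
between the layouts of $B$ and $B+x$ is $\Order(tL)\,\mu(x)$.
\end{theorem}

The construction and its analysis are in Appendix~\ref{app:memory}.


\section{A data structure for the gap-free HIMA}\label{sec:hima}

We now prove Theorem~\ref{th:main1}. We partition $S$ into blocks with few
distinct sizes, and let Theorem~\ref{th:few} lay out the blocks. The partition
is built in rounds. Each round chooses a table, hashes the objects covered by
the table into groups of polylogarithmic expected cardinality, and splits every
group into blocks whose sizes are prescribed by the table.

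Let $h$ be the power of two with $2^{18}L^4\le h<2^{19}L^4$, and put
\[
J=\log(h/8)=\Order(\log L),\qquad u=LJ,\qquad \eta=\frac{L}{16h}=\Theta(L^{-3}).
\]
A group will consist of $u$ rows with $h$ cells in each row. A table will
tolerate changes to an $\eta$ fraction of the set.

\subsection{Tables}

A \emph{proper table} is a tuple $\tau=(e_1,\dots,e_L;\,y_1,\dots,y_L;\,q)$ of
integers with $e_a,q\in[N]$ and $|y_a|\le N$. Here $q$ will be the number of
groups, and $K=quh$ the number of cells. The table \emph{covers} an object $x$
if
\[
\mu(x)=\sum_{a=1}^L\varphi_a(x)\,e_a
\qquad\mbox{for some }\varphi(x)\in\{-1,0,1\}^L .
\]
We let $\varphi(x)$ be the lexicographically first such vector. For a set $X$ of
covered objects, we write $\varphi_a(X)=\sum_{x\in X}\varphi_a(x)$, so that
$\mu(X)=\sum_a\varphi_a(X)e_a$.

Let $C$ be the set of objects of $S$ covered by $\tau$. We call $\tau$
\emph{valid for $S$} if:
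\begin{enumerate}
\item[(V1)] $|C|\ge|S|/4$ and $|S|\le32LK$.
\item[(V2)] For every $a\in[L]$, a $(1/K)$-cell of $C$ is $e_a$-flexible with
probability at least $1/4$.
\item[(V3)] For every $a\in[L]$, $|\varphi_a(C)/(2qu)-y_a|\le L^2$.
\end{enumerate}
There is one more table, the \emph{final table} $\bot$, which is valid for $S$
if $|S|\le16Luh$. By (V2), it is the only table that is valid for the empty set.
The set $\mathcal{T}$ of all tables has $2^{\Order(L^2)}$ elements.

\begin{lemma}\label{lem:table}
For every set $S$, some table is valid for all sets $S'$ with
$|S\triangle S'|\le\eta|S|$.
\end{lemma}

\begin{proof}
Let $m=|S|$. If $m<8Luh$, take $\bot$. Otherwise, let
$q=\lfloor m/(8Luh)\rfloor$, so that
\[
8LK\le m\le16LK .
\]
Theorem~\ref{th:entropy} with $\lambda=1/K$ gives a set $S^*$ with
$|S^*|\ge m-4LK\ge m/2$.

We choose the numbers $e_a$ by the standard argument about dissociated
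sets~\cite{TV06}. Let $D$ be a maximal subset of $S^*$ whose subsets have
pairwise distinct total sizes. Then $D\neq\emptyset$ and $2^{|D|}\le N+1$, so
$|D|\le L$. Let $e_1,\dots,e_L$ list the sizes of the objects in $D$, with
repetitions if necessary. For $x\in S^*\setminus D$, two distinct subsets of
$D+x$ have the same total size. Exactly one of them contains $x$, by the choice
of $D$. Hence $x$ is covered, and so all of $S^*$ is covered. Finally, let $y_a$
be an integer nearest to $\varphi_a(C)/(2qu)$, where $C$ is the covered part
of~$S$.

Consider $S'$ with $|S\triangle S'|\le\eta m$, and let $C'$ be its covered part.
Then $C'\supseteq S^*\cap S'$ and $|C\triangle C'|\le\eta m$.

For (V1), we have $|C'|\ge(1/2-\eta)m\ge(1+\eta)m/4\ge|S'|/4$ and
$|S'|\le2m\le32LK$.

For (V2), each $e_a$ is the size of an object of $S^*$. So a $(1/K)$-cell of
$S^*$ is $e_a$-flexible with probability at least $1/2$. This cell contains an
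object of $S^*\setminus S'$ with probability at most
$\eta m/K\le16L\eta\le1/4$. Thus a $(1/K)$-cell of $S^*\cap S'$ is
$e_a$-flexible with probability at least $1/4$. By monotonicity, so is a
$(1/K)$-cell of $C'$.

For (V3), we have
\[
\left|\frac{\varphi_a(C')}{2qu}-y_a\right|
\le\frac12+\frac{\eta m}{2qu}\le\frac12+8\eta Lh=\frac{1+L^2}{2}\le L^2 .
\]
Hence the table is valid for $S'$.
\qed
\end{proof}

\subsection{Algorithm for choosing a table}

The next lemma plays the role that phases play in the CRAM. Its proof combines
two known devices: scoring by the distance to a bad input~\cite{DL09}, and
exponentially distributed shifts~\cite{MPX13}.

\begin{lemma}\label{lem:choose}
Using the random tape, we can assign to every set $S$ a table $\tau(S)$ that is
valid for $S$, in such a way that for all $S$ and $x\notin S$,
\[
\Pr[\tau(S)\ne\tau(S+x)]=\Order\!\left(\frac{L^5}{|S|+1}\right).
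\]
\end{lemma}

\begin{proof}
Form a graph on all sets of total size at most $N$, in which $S$ and $S+x$ are
joined by an edge of length $1/(|S|+1)$. The \emph{score} $s_\tau(S)$ is the
minimum of $\eta/2$ and the length of a shortest path from $S$ to a set for
which $\tau$ is not valid. Tables that are not valid for $S$ have score $0$.

The table of Lemma~\ref{lem:table} has score $\eta/2$. Indeed, a path from $S$
to a set for which it is not valid has $j>\eta|S|$ edges. Each of them has
length at least $1/(|S|+j)$, and $j/(|S|+j)\ge\eta/(1+\eta)\ge\eta/2$.

For every table $\tau$, the tape provides an independent exponential random
variable $\xi_\tau$ with rate $\rho=(2/\eta)\ln(|\mathcal{T}|N)=\Order(L^5)$.
Let $\tau(S)$ maximize $s_\tau(S)+\xi_\tau$ among the tables valid for $S$. Ties
have probability zero. With probability at least $1-1/N$, all $\xi_\tau$ are
smaller than $\eta/2$. In that event, for every $S$, the table $\tau(S)$ is also
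the maximizer among \emph{all} tables.

Fix $S$ and $x$, and put $w=1/(|S|+1)$. Each score changes by at most $w$ when
$x$ is added. So the maximizer among all tables stays the same if it wins by a
margin of more than $2w$. Fix a table $\tau$ and all shifts other than
$\xi_\tau$. There is a real number $z$ such that $\tau$ wins for $S$ when
$\xi_\tau>z$, and wins by more than $2w$ when $\xi_\tau>z+2w$. For every
real~$z$,
\[
\Pr[\xi_\tau>z+2w]\ \ge\ \exp(-2\rho w)\,\Pr[\xi_\tau>z].
\]
Averaging over the other shifts and summing over $\tau$, we see that the margin
exceeds $2w$ with probability at least $\exp(-2\rho w)\ge1-2\rho w$. Therefore
$\Pr[\tau(S)\ne\tau(S+x)]\le2\rho w+1/N\le(2\rho+1)w$.
\qed
\end{proof}

\subsection{Algorithm for forming blocks}\label{sec:blocks}

Let $\tau$ be a proper table that is valid for $S$, and let $C$ be the covered
part of $S$. The tape gives every object of $C$, independently and uniformly,
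\begin{itemize}
\item[$\bullet$] one of $q$ \emph{groups};
\item[$\bullet$] one of the $u$ \emph{rows} of that group, which are indexed by
the pairs $(a,i)$ with $a\in[L]$ and $0\le i<J$;
\item[$\bullet$] one of the $h$ \emph{positions} in that row;
\item[$\bullet$] one bit.
\end{itemize}
These values depend only on the object, on $q$, and on the tape. Each of the $K$
positions defines a cell $(U,R)$, where $U$ consists of the objects sent there
and $R$ of those among them whose bit is $1$. This cell is distributed as a
$(1/K)$-cell of $C$. The \emph{draft} of a row is the union of the sets $R$ of
its $h$ cells.

We identify a group $G$ with its set of objects, and call it \emph{good} if the
following hold for every $a\in[L]$:
\begin{enumerate}
\item[(G1)] $|\varphi_a(G)-2uy_a|<h/16$.
\item[(G2)] The draft $X$ of each row of $G$ satisfies
$|\varphi_a(X)-y_a|\le h/(16L)$.
\item[(G3)] Each row of $G$ has at least $h/8$ cells that are $e_a$-flexible.
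\end{enumerate}

\begin{lemma}\label{lem:good}
All $q$ groups are good with probability at least $1-N^{-2}$.
\end{lemma}

\begin{proof}
Fix a group $G$, a row of $G$ with draft $X$, and $a\in[L]$.

Each object of $C$ belongs to $G$ independently with probability $1/q$. By (V3),
the mean of $\varphi_a(G)$ is within $2uL^2\le h/32$ of $2uy_a$. By (V1), its
variance is at most $|C|/q\le32Luh$. Lemma~\ref{lem:bernstein} with $z=h/32$
shows that (G1) fails with probability at most
$2\exp(-\Omega(h/(Lu)))=2\exp(-\Omega(L^2/\log L))$.

Each object of $C$ belongs to $X$ independently with probability $1/(2qu)$. The
mean of $\varphi_a(X)$ is within $L^2\le h/(32L)$ of $y_a$, and its variance is
at most $16Lh$. Lemma~\ref{lem:bernstein} with $z=h/(32L)$ shows that (G2) fails
for this row with probability at most $2\exp(-h/(2^{16}L^3))$.

For (G3), regard each pair of a position and a bit as a bin. By (V2) and
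monotonicity, Lemma~\ref{lem:na} applies to the $h$ cells of the row. So (G3)
fails for this row with probability at most $\exp(-h/32)$.

For large $L$, all three bounds are at most $2\exp(-4L)$. There are at most
$3quL\le3NuL$ conditions in total, and $6NuL\exp(-4L)\le N^{-2}$.
\qed
\end{proof}

In a good group, the flexible cells can correct the random errors of the
drafts. This is in the spirit of the absorbing method~\cite{RRS06}. The
corrected drafts then record, in binary, the random error of the group itself.

\begin{lemma}\label{lem:split}
There is a set of at most $u+2$ numbers, depending only on $\tau$, such that
every good group can be partitioned into blocks whose total sizes belong to
this set.
\end{lemma}

\begin{proof}
Let $G$ be good. Put $Z=\sum_ay_ae_a$ and
$\delta_a=\varphi_a(G)-2uy_a+h/16$. By (G1), $\delta_a$ is an integer with
$0<\delta_a<h/8=2^J$. Write $\delta_a=\sum_{i=0}^{J-1}\beta_{a,i}2^i$ with
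$\beta_{a,i}\in\{0,1\}$.

We turn the draft $X$ of row $(a,i)$ into a block of size exactly
$Z+\beta_{a,i}2^ie_a$. The required change of size is
\[
\sum_{b=1}^L\bigl(y_b-\varphi_b(X)\bigr)e_b+\beta_{a,i}2^ie_a .
\]
By (G2), this is a sum of at most $h/16+2^{J-1}=h/8$ terms of the form
$\pm e_b$. Process the terms one at a time. For a term $\pm e_b$, take an
$e_b$-flexible cell $(U,R)$ of the row that has not been used yet. One exists by
(G3), since fewer than $h/8$ cells have been used. Replace $R$ in the draft by a
subset of $U$ of size $\mu(R)\pm e_b$. The cells are disjoint, so these
replacements do not interfere with each other or with other rows.

The $u$ blocks obtained in this way have total size $uZ+\sum_a\delta_ae_a$. All
other objects of $G$ form one more block. Since
\[
\mu(G)=\sum_a\varphi_a(G)e_a=\sum_a\delta_ae_a+2uZ-\frac{h}{16}\sum_ae_a ,
\]
that block has size $Z'=uZ-(h/16)\sum_ae_a$. Every block therefore has size $Z$,
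$Z'$, or one of the $u$ values $Z+2^ie_a$.
\qed
\end{proof}

We make all choices in this proof by a fixed lexicographic rule. The blocks of a
group are then determined by $\tau$, the objects in the group, and their hash
values. Empty blocks are always discarded.

\subsection{Algorithm for \texttt{insert} and \texttt{delete}}

An operation computes the layout of the new set as defined below, and moves the
objects whose addresses differ. No other state is kept, so the allocator is
history independent.

Divide $S$ into $L$ \emph{classes}, where class $k$ contains the objects with
sizes in $[2^k,2^{k+1})$, for $0\le k<L$. Each class is processed separately.
Let $S_1$ be the set of its objects. Round $\ell=1,2,\dots$ proceeds as follows.
\begin{enumerate}
\item Choose $\tau_\ell=\tau(S_\ell)$ by Lemma~\ref{lem:choose}.
\item If $\tau_\ell=\bot$, make $S_\ell$ a single block and stop.
\item Otherwise, hash the covered objects of $S_\ell$ into groups as in
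Section~\ref{sec:blocks}. Split each good group by Lemma~\ref{lem:split}, and
make each other group a single block.
\item Let $S_{\ell+1}$ be the set of objects of $S_\ell$ that $\tau_\ell$ does
not cover.
\end{enumerate}
Each pair of a class and a round has its own independent shifts and hash values.
Let $\Pi_0(S)$ be the resulting partition of $S$. If all groups were good, put
$\Pi(S)=\Pi_0(S)$. Otherwise, let $\Pi(S)$ consist of the single block $S$.

Finally, regard each block of $\Pi(S)$ as one object, whose name is its set of
members. Lay out the blocks by Theorem~\ref{th:few}, using an independent part
of the tape. Inside each block, store the members in the order of their names.
The resulting layout occupies exactly $[0,\mu(S))$.

\subsection{Cost analysis}

By (V1), every round with a proper table removes at least a quarter of the
remaining objects. So a class has at most $3L$ rounds. By Lemma~\ref{lem:split},
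the blocks of $\Pi(S)$ always have at most
\[
t=3L^2(u+2)=\Order(L^3\log L)
\]
distinct sizes. For two partitions $\Pi$ and $\Pi'$, let
$\mu(\Pi\triangle\Pi')$ be the sum of the sizes of the blocks that belong to
exactly one of them.

\begin{lemma}\label{lem:stable}
For all $S$ and $x\notin S$,
$\ \Ex[\mu(\Pi(S)\triangle\Pi(S+x))]=\Order(L^6\log L)\,\mu(x)$.
\end{lemma}

\begin{proof}
The sets $S_\ell$ and the tables $\tau_\ell$ depend on the shifts, but not on
the hash values. Lemma~\ref{lem:good} therefore applies to every round, and some
group fails to be good with probability at most $3L^2N^{-2}\le1/N$. The same
holds for $S+x$. The quantity in the lemma never exceeds $2N$, so these events
contribute at most $4$ to its expectation. It remains to bound
$\Ex[\mu(\Pi_0(S)\triangle\Pi_0(S+x))]$.

Only the class of $x$ is affected, and every object in it has size less than
$2\mu(x)$. Compare the two runs on this class. Call round $\ell$ \emph{critical}
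if, in each earlier round, both runs chose the same proper table and that table
did not cover $x$. In a critical round, the inputs of the two runs are $S_\ell$
and $S_\ell+x$, and all earlier blocks agree. Whether round $\ell$ is critical,
and the set $S_\ell$, depend only on the shifts of earlier rounds. Condition on
those shifts, and let $m=|S_\ell|$. A critical round has four possible outcomes.
\begin{enumerate}
\item \emph{The tables differ.} By Lemma~\ref{lem:choose}, this has probability
$\Order(L^5/(m+1))$. All remaining blocks of both runs together have size at
most $4(m+1)\mu(x)$. The expected contribution is $\Order(L^5)\mu(x)$ per round,
and $\Order(L^6)\mu(x)$ over all rounds.
\item \emph{Both tables are $\bot$.} Then $m+1\le16Luh$, and the two last blocks
have total size $\Order(Luh)\mu(x)$.
\item \emph{The tables are equal and proper, and cover $x$.} All later rounds
are identical. In this round, only the group of $x$ differs. Given the shifts,
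the expected number of other objects in that group is at most $m/q\le32Luh$, by
(V1). The expected contribution is $\Order(Luh)\mu(x)$.
\item \emph{The tables are equal and proper, and do not cover $x$.} The round
produces the same blocks in both runs, and the next round is critical.
\end{enumerate}
No critical round follows outcome 1, 2, or 3. So outcomes 2 and 3 occur at most
once in total. Since $Luh=\Order(L^6\log L)$, the lemma follows.
\qed
\end{proof}

\begin{proof}(of Theorem~\ref{th:main1})
Condition on $\Pi=\Pi(S)$ and $\Pi'=\Pi(S+x)$. They are independent of the
randomness used in Theorem~\ref{th:few}. Pass from $\Pi$ to $\Pi\cap\Pi'$ by
deleting one block at a time, and then to $\Pi'$ by inserting one block at a
time. Each intermediate set of blocks is contained in $\Pi$ or in $\Pi'$. It
therefore has total size at most $N$ and at most $t$ distinct sizes. By
Theorem~\ref{th:few} and the triangle inequality, the expected distance between
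the layouts of $\Pi$ and $\Pi'$ is $\Order(tL)\,\mu(\Pi\triangle\Pi')$.

An object keeps its address if its block occurs in both partitions at the same
address. So the cost of the operation is at most the distance between the two
layouts of blocks. By Lemma~\ref{lem:stable}, the expected overhead is
$\Order(tL\cdot L^6\log L)=\Order(L^{10}\log^2L)$.
\qed
\end{proof}


\section{Concluding remarks}\label{sec:conclusion}

Objects of arbitrary sizes can be stored contiguously and history independently
with polylogarithmic expected overhead. The overhead is polylogarithmic in the
capacity when no gaps are allowed, and in $1/\eps$ when an $\eps$ fraction of
the space may be wasted.

Two questions remain. The first is the exponent of the logarithm, which lies
between $1$ and $10$. In particular, we do not know whether history independence
costs more than a constant factor. The second is the running time. The validity
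of a table depends only on the multiset of sizes, so the scores in
Lemma~\ref{lem:choose} can be found by exhaustive search, but we have no
efficient way to compute them.


\newpage
\appendix
\section*{Appendix}

\section{Memory management}\label{app:memory}

Here we prove Theorem~\ref{th:few}. For each size $b$, let $n_b$ be the number
of objects of size $b$. We create \emph{slots} $(b,1),\dots,(b,n_b)$, each of
length $b$. The layout is given by an assignment of the objects to the slots and
an order of the slots.

\medskip
\noindent
\textbf{Assigning objects to slots:}
This is the worker-task assignment problem studied in~\cite{BKPTW22}, and a
simple rule is enough for us. The tape gives every pair of an object $z$ and an
index $i$ an independent uniform priority in $[0,1]$. For $i=1,\dots,n_b$ in
turn, slot $(b,i)$ receives the unassigned object $z$ of size $b$ for which
$(z,i)$ has the smallest priority.

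\medskip
\noindent
\textbf{Ordering the slots:}
The tape gives every size $b$ a uniform offset $r_b\in\{0,\dots,2^L-1\}$. For
$0\le j\le L$, put
\[
c_{b,j}(n)=n-\bigl((n+r_b)\bmod2^j\bigr),
\]
so that $n=c_{b,0}(n)\ge c_{b,1}(n)\ge\dots\ge c_{b,L}(n)$. The \emph{height} of
slot $(b,i)$ is the largest $j\le L$ with $i\le c_{b,j}(n_b)$. The
\emph{weight} of a slot of length $b$ and height $j$ is $b2^j$. Starting at
address $0$, we place the slots side by side in order of decreasing weight, and
break ties by the pair $(b,i)$.

\begin{proof}(of Theorem~\ref{th:few})
For every $b$ and every $j\ge0$, fewer than $2^{j+1}$ slots of length $b$ have
height at most $j$. For $j<L$, this is because their indices exceed
$c_{b,j+1}(n_b)$. For $j\ge L$, it is because $n_b<2^L$. Taking the largest $j$
with $b2^j\le W$, if there is one, we see that the slots of length $b$ and
weight at most $W$ have total length at most $2W$. So if there are at most $t$
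sizes, all slots of weight at most $W$ have total length at most $2tW$.

Now insert an object $x$ of size $b$, and let $n=n_b$ before the insertion. Let
$j^*$ be the largest $j\le L$ such that $2^j$ divides $n+1+r_b$, and put
$W=b2^{j^*}$. For $j>j^*$, we have $c_{b,j}(n+1)=c_{b,j}(n)$. Hence the slots of
weight greater than $W$, and their weights, are the same before and after the
insertion. They form a common prefix of the two orders and keep their addresses.
The other slots have total length at most $2tW$. Since $\Pr[j^*\ge j]=2^{-j}$
for $0\le j\le L$, we have $\Ex[W]\le(L+1)b$.

It remains to count the objects that change slots. They all have size $b$. Run
the assignment rule with and without $x$. We claim that before step $i\le n+1$,
the run with $x$ has the same unassigned objects as the other run, plus one
extra object. This is true for $i=1$. At a step $i\le n$, both runs choose the
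same object unless the extra object has the smallest priority. In that case, the
object chosen by the run without $x$ becomes the new extra object. So the claim
is preserved.

The priorities of step $i$ are independent of the earlier steps, so the two
choices differ with probability $1/(n-i+2)$. Counting also the new slot, the
expected number of slots with a new occupant is
$\sum_{i=1}^{n+1}1/i=\Order(L)$. The expected distance between the layouts is
therefore at most $2t(L+1)b+\Order(L)b=\Order(tL)\mu(x)$.
\qed
\end{proof}


\section{A data structure for the extended HIMA}\label{app:extended}

Here we prove Theorem~\ref{th:main2}. As in~\cite{FKSW24}, very small objects
are left to Kuszmaul's allocator. To keep the combination history independent,
we run that allocator inside pages of equal size, and treat the pages as
ordinary objects.

We may assume that $1/\eps$ is a power of two and that $\eps$ is smaller than a
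suitable constant. We shall use the addresses below $(1+36\eps)\mu(S)$. The
theorem then follows by scaling $\eps$ by a constant factor. Write
$F=\log^{10}\eps^{-1}(\log\log\eps^{-1})^2$.

\begin{lemma}\label{lem:fixed}
For every power of two $M$, there is a history-independent allocator that
stores every set $S$ with $\mu(S)\le M$ within $[0,\mu(S)+9\eps M)$ and has
expected overhead $\Order(F)$.
\end{lemma}

\begin{proof}
If $M\le\eps^{-7}$, use Theorem~\ref{th:main1}. Otherwise, $\eps^7M$ is an
integer. Let $P=\eps M$. Call an object \emph{small} if its size is at most
$\eps^6M=\eps^5P$, and \emph{large} otherwise. All random choices below use
independent parts of the tape.

\smallskip
\noindent
\emph{Pages and large objects.}
Let $V$ be the total size of the small objects. Take $\theta$ uniform in
$(0,1)$, and create pages $1,\dots,p$ of size $P$, where
\[
p=\left\lceil\frac{V}{(1-3\eps)P}+\theta\right\rceil .
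\]
Their total size is at most $V/(1-3\eps)+2P\le V+8\eps M$. In particular,
$1\le p\le2/\eps$. Round the size of each large object up to a multiple of
$\eps^7M$. This at most doubles its size. There are at most $\eps^{-6}$ large
objects, so the total grows by at most $\eps M$.

The pages and the rounded large objects thus have total size at most
$\mu(S)+9\eps M\le2M$. Lay them out by Theorem~\ref{th:main1}, in units of
$\eps^7M$ and with $N=2\eps^{-7}$. We call the result the \emph{outer layout}.
It depends on the small objects only through $p$.

\smallskip
\noindent
\emph{Small objects.}
The tape describes an infinite sequence of independent \emph{trials}. In a
trial, every pair of an object and a page number has an independent uniform
priority. Each small object goes to the page in $[p]$ for which its priority is
smallest; this is rendezvous hashing~\cite{TR98}. The trial also has a threshold
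that is uniform in $[(1-2\eps)P,(1-\eps)P]$. It \emph{succeeds} if no page
receives a total size above the threshold.

We use the first successful trial, and arrange the objects inside each page by
Lemma~\ref{lem:kuszmaul}. If the content of a page changes from $A$ to $A'$, the
expected cost inside the page is $\Order(\log\eps^{-1})\,\mu(A\triangle A')$.
This follows by passing through $A\cap A'$ one object at a time.

Call a trial \emph{risky} if some page receives more than $(1-2\eps)P$. Only a
risky trial can fail. A page has expected load $V/p\le(1-3\eps)P$, and the
squares of the small sizes sum to at most $\eps^6M^2=\eps^4P^2$. By Hoeffding's
inequality, a trial is risky with probability at most
$p\exp(-2/\eps^2)\le\eps^2$. In particular, some trial succeeds with probability
one.

\smallskip
\noindent
\emph{Cost.}
An object can move only if it or its page moves in the outer layout, if it
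changes pages, or if it moves inside its page. No operation costs more than $M$.
If the inserted object $x$ is large, only the outer layout changes, and the
expected cost is $\Order(F)\mu(x)$. Suppose that $x$ is small, and condition
on~$\theta$. The number of pages either stays the same or grows by one.

First suppose that it stays the same. Then the outer layout is unchanged. In
every trial, the maximum load of a page grows by an amount between $0$ and
$\mu(x)$. So the two sets use different trials only if the first trial that
succeeds for $S$ fails for $S+x$. For a given trial to succeed for $S$ and fail
for $S+x$, it must be risky for $S+x$, and its threshold must fall between the
two maximum loads. This has probability at most
\[
\eps^2\cdot\frac{\mu(x)}{\eps P}=\frac{\mu(x)}{M}.
\]
The first $i$ trials all fail for $S$ with probability at most $\eps^{2i}$.
Hence the two sets use different trials with probability at most $2\mu(x)/M$,
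which contributes at most $2\mu(x)$ to the expected cost. If they use the same
trial, then $x$ is added to one page, at expected cost
$\Order(\log\eps^{-1})\mu(x)$.

Next suppose that the number of pages grows from $p$ to $p+1$. Over the choice
of $\theta$, this has probability at most $2\mu(x)/P$. So it is enough to bound
the conditional expected cost by $\Order(FP)$. Inserting a page into the outer
layout costs $\Order(FP)$ in expectation. The first trial fails for at least one
of the two sets with probability at most $2\eps^2$, which contributes at most
$2\eps^2M\le P$. Otherwise, both sets use the first trial. The objects that
change pages are then those that this trial sends to page $p+1$. Even without
requiring that the trial succeed, their expected total size is only
$V/(p+1)\le P$. Moving them and inserting $x$ therefore contributes
$\Order(P\log\eps^{-1})$.
\qed
\end{proof}

\begin{proof}(of Theorem~\ref{th:main2})
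Take $\theta'$ uniform in $[0,1)$, independently of everything else. For a
nonempty set $S$, use the allocator of Lemma~\ref{lem:fixed} with
\[
M(S)=2^{\lceil\log\mu(S)+\theta'\rceil}.
\]
Since $\mu(S)\le M(S)<4\mu(S)$, all objects lie within
$[0,(1+36\eps)\mu(S))$.

Consider the insertion of $x$. If $\mu(S)\le\mu(x)$, the cost is at most
$2\mu(x)$. Otherwise, $M(S)\ne M(S+x)$ has probability at most
$\log(1+\mu(x)/\mu(S))\le2\mu(x)/\mu(S)$. In that event the cost is at most
$2\mu(S)$, so it contributes at most $4\mu(x)$ to the expectation. For every
$\theta'$ with $M(S)=M(S+x)$, Lemma~\ref{lem:fixed} bounds the expected cost by
$\Order(F)\mu(x)$. The expected overhead is therefore $\Order(F)$.
\qed
\end{proof}

\end{document}
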